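\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{im}

\title[Non-vanishing of $L^2$ Hodge numbers]{Non-vanishing of the $L^2$ Hodge numbers of non-positively curved compact K\"ahler manifolds}
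\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with non-positive sectional curvature and ample canonical bundle. We prove that its universal cover carries non-zero $L^2$ harmonic forms of every type $(p,n-p)$, so that $(-1)^{n-p}\chi(\Omega_X^p)\geq 1$ for all $p$. This extends Gromov's non-vanishing theorem from negative to non-positive curvature, and the hypothesis on the canonical bundle is necessary. Along the way we extend the estimate of Donnelly--Fefferman and Gromov to all K\"ahler metrics dominated by the complex Hessian of a function with self-bounded gradient.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a compact K\"ahler manifold $X$ of dimension $n$ is how the sign of its curvature constrains the Euler characteristics $\chi(\Omega_X^p)$, and with them the topological Euler characteristic $e(X)=\sum_p(-1)^p\chi(\Omega_X^p)$. Let $M$ be the universal cover of $X$ and $\sH^{p,q}(M)$ its space of $L^2$ harmonic $(p,q)$-forms. The von Neumann dimension of this space is the \emph{$L^2$ Hodge number} $h^{p,q}_{(2)}(X)$. It vanishes only if the space does, and Atiyah's index theorem \cite{At} gives
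\begin{equation}\label{atiyah}
\chi(\Omega_X^p)=\sum_q(-1)^q\,h^{p,q}_{(2)}(X).
\end{equation}
For negative sectional curvature the question was answered by M. Gromov \cite{Gr}. His theorem has a vanishing part, $\sH^{p,q}(M)=0$ for $p+q\neq n$, and a non-vanishing part, $\sH^{p,q}(M)\neq 0$ for $p+q=n$. It applies to all \emph{K\"ahler hyperbolic} manifolds, those whose K\"ahler form has a bounded primitive on $M$.

In non-positive curvature the natural primitive grows linearly. J. Cao and F. Xavier \cite{CX}, and independently J. Jost and K. Zuo \cite{JZ}, showed that this suffices for the vanishing part, so that $(-1)^{n-p}\chi(\Omega_X^p)\geq 0$. Their work leaves open the problem of deciding when the non-vanishing part holds. It fails for tori, and Gromov's proof rests on a spectral gap which a primitive of linear growth does not provide. For this reason the Chern number inequalities of P. Li \cite{Li} were obtained only in a weakened form in non-positive curvature. In a related direction, Li and F. Zheng \cite{LZ} conjectured that $(-1)^ne(X)>0$ if the bisectional curvature is non-positive and the Ricci curvature is negative definite at some point.

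In this paper we solve the non-vanishing problem for non-positive sectional curvature, in every dimension and every bidegree.

\begin{theorem}\label{main}
Let $X$ be a connected compact K\"ahler manifold of dimension $n\geq 1$ with non-positive sectional curvature. The following are equivalent.
\begin{enumerate}
\item The canonical bundle $K_X$ is ample.
\item $\sH^{p,n-p}(M)\neq 0$ for every $p=0,\ldots,n$.
\item $(-1)^{n-p}\chi(\Omega_X^p)\geq 1$ for every $p=0,\ldots,n$.
\item Some Chern number of $X$ is non-zero.
\item The Ricci curvature is negative definite at some point.
\end{enumerate}
\end{theorem}

The new implication is (i)$\Rightarrow$(ii). For surfaces it can be read off from Noether's formula and the Miyaoka--Yau inequality. When the conditions fail, a theorem of G. Liu \cite{Liu} says that a finite cover of $X$ is a bundle of flat tori.

Adding the inequalities in (iii) gives
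$$(-1)^ne(X)\geq n+1.$$
More generally all the inequalities of \cite{Li} for K\"ahler hyperbolic manifolds hold for $X$ (Corollary \ref{chern}). We do not prove the conjecture of Li and Zheng under its weaker curvature hypothesis, and we do not prove that $X$ is K\"ahler hyperbolic or that $M$ has a spectral gap.

The proof runs as follows. On a Euclidean ball of radius $R$, the lowest Dirichlet eigenvalue of the Laplacian on forms has order $R^{-2}$. We show that on the balls of $M$ it is much larger than $R^{-2}$ in all degrees other than $n$. If $\sH^{p,n-p}(M)$ were zero, this quantitative exactness would extend to the whole Dolbeault complex of $(p,\ast)$-forms. An index computation shows that this is impossible.

The eigenvalue bound has two ingredients. The first needs no assumption on curvature. For a real function $\psi$ put $\sQ\psi=i\partial\psi\wedge\bar\partial\psi$.

\begin{theorem}\label{estimate}
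Let $(U,\omega)$ be a K\"ahler manifold of dimension $n$ which has a smooth plurisubharmonic exhaustion. Suppose that a smooth function $\psi$ and a constant $\ell>0$ satisfy
$$\omega\leq\ddbar\psi,\qquad \sQ\psi\leq \ell^2\,\ddbar\psi .$$
Then every smooth compactly supported form $s$ of degree different from $n$ satisfies
$$\|s\|^2\leq C_n\,\ell^2\left(\|ds\|^2+\|d^*s\|^2\right),$$
where norms and adjoints are those of $\omega$, and $C_n$ depends only on $n$.
\end{theorem}

For $\omega=\ddbar\psi$ this is the estimate of Donnelly--Fefferman \cite{DF} and Gromov; see also \cite{McN}. The point here is that the constant does not depend on an upper bound for $\ddbar\psi$ in terms of $\omega$. The second ingredient is the construction of such functions $\psi$ on the ball of radius $R$ in $M$, with $\ell=o(R)$. The squared distance gives only $\ell=O(R)$. We show that a failure to do better would produce arbitrarily large flat complex discs in $M$, and these are excluded by the ampleness of $K_X$.

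Theorem \ref{estimate} is proved in Section 2. The functions $\psi$ are constructed in Sections 3 and 4, and Theorem \ref{main} is proved in Section 5. Section 6 lists numerical consequences.

\section{Variation of the spectral gap}

In this section $(Y,\omega)$ is a complete K\"ahler manifold of dimension $n$. We write
$$\sE(s)=\left(\|ds\|^2+\|d^*s\|^2\right)^{1/2}=\|\Delta^{1/2}s\|.$$
Smooth compactly supported forms are dense in the domain of $\sE$. The Lefschetz operators $L$ and $\Lambda$ are bounded in terms of $n$ and commute with $\Delta$.

For a real $(1,1)$-form $\theta$ set $K_\theta=[\Lambda,\theta\wedge\cdot\,]$. In a unitary frame in which $\theta$ is diagonal with eigenvalues $\theta_j$, this operator multiplies $dz_I\wedge d\bar z_J$ by $\sum_j\theta_j-\sum_{j\in I}\theta_j-\sum_{j\in J}\theta_j$. Hence $K_\omega=n-k$ on $k$-forms. The same formula shows that, if $\theta$ is bounded, then
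\begin{equation}\label{variation}
\|s\|^2_{\omega+h\theta}=\|s\|^2+h\ip{K_\theta s}{s}+O(h^2)\|s\|^2
\end{equation}
as $h\to0$, uniformly in $s$. The next lemma is Gromov's argument in \cite{Gr}, with $\theta$ in place of $\omega$.

\begin{lemma}\label{commutator}
Let $\theta=d\beta$ be a bounded real $(1,1)$-form with $\beta$ bounded. There is a constant $c=c(n)$ such that, for all $s$ in the domain of $\sE$,
$$|\ip{K_\theta s}{s}|\leq c\,\|\beta\|_\infty\,\|s\|\,\sE(s).$$
\end{lemma}

\begin{proof}
By density we may work with compactly supported forms. From $\theta\wedge s=d(\beta\wedge s)+\beta\wedge ds$ we get
$$|\ip{\theta\wedge s}{s'}|\leq\|\beta\|_\infty\left(\|s\|\,\sE(s')+\sE(s)\,\|s'\|\right).$$
Apply this to both terms of $\ip{K_\theta s}{s}=\ip{\theta\wedge s}{Ls}-\ip{\theta\wedge\Lambda s}{s}$.
\end{proof}

Let $N(\omega)\in(0,\infty]$ be the least constant such that $\|s\|\leq N(\omega)\,\sE(s)$ for all forms of degree different from $n$. Taking $\theta=\omega$ in the lemma gives Gromov's estimate
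\begin{equation}\label{gromov}
N(\omega)\leq c\,\|\beta\|_\infty\qquad\text{if }\omega=d\beta .
\end{equation}

The Laplacian on coexact $k$-forms is unitarily equivalent to the Laplacian on exact $(k+1)$-forms, and one of $k$, $k+1$ differs from $n$. Therefore $N(\omega)$ is finite if and only if the operator $d$ on $L^2$ has closed range and its cohomology vanishes outside degree $n$. In that case
\begin{equation}\label{formulaN}
N(\omega)^2=\sup_{0\neq\alpha\in\im d}\frac{m_\omega(\alpha)}{\|\alpha\|^2},
\qquad m_\omega(\alpha)=\min_{d\sigma=\alpha}\|\sigma\|^2=\ip{\Delta^{-1}\alpha}{\alpha}.
\end{equation}
In particular, if $\omega$ is replaced by a uniformly equivalent K\"ahler metric, then $N$ changes by a factor controlled by the ratio of the two $L^2$ norms. For exact deformations there is also an additive bound.

\begin{prop}\label{path}
Let $\omega_a=\omega_0+a\,d\beta$, $0\leq a\leq1$, be uniformly equivalent complete K\"ahler metrics, with $\beta$ bounded. If $N(\omega_1)<\infty$, then
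$$N(\omega_0)\leq N(\omega_1)+\frac{3c}{2}\int_0^1\|\beta\|_{\infty,\omega_a}\,da .$$
\end{prop}

\begin{proof}
By \eqref{formulaN} the function $a\mapsto N(\omega_a)$ is finite and Lipschitz. Fix $a\in(0,1)$ and put $N=N(\omega_a)$ and $b=\|\beta\|_{\infty,\omega_a}$. Unmarked norms and operators refer to $\omega_a$. For small $h$ of either sign, choose $\alpha\in\im d$ with $\|\alpha\|=1$ and
$$\frac{m_{\omega_{a+h}}(\alpha)}{\|\alpha\|^2_{\omega_{a+h}}}\geq N(\omega_{a+h})^2-h^2.$$
We estimate the numerator and the denominator separately.

The primitive $\sigma=d^*\Delta^{-1}\alpha$ satisfies $\|\sigma\|\leq N$ and $\sE(\sigma)=1$. By \eqref{variation} and Lemma \ref{commutator},
$$m_{\omega_{a+h}}(\alpha)\leq\|\sigma\|^2_{\omega_{a+h}}\leq N^2+cbN|h|+O(h^2).$$

Next write $\alpha=\alpha'+\alpha''$, where $\alpha'$ and $\alpha''$ have spectral support in $[N^{-2},4N^{-2}]$ and $(4N^{-2},\infty)$ respectively. The choice of $\alpha$ gives
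$$N^2-O(|h|)\leq\ip{\Delta^{-1}\alpha}{\alpha}\leq N^2\left(1-\tfrac34\|\alpha''\|^2\right),$$
so $\|\alpha''\|=O(|h|^{1/2})$. Since $\sE(\alpha')\leq 2/N$ and $K_{d\beta}$ is a bounded operator, Lemma \ref{commutator} applied to $\alpha'$ yields
$$\|\alpha\|^2_{\omega_{a+h}}\geq 1-\frac{2cb}{N}|h|-O(|h|^{3/2}).$$
Altogether $N(\omega_{a+h})^2\leq N^2+3cbN|h|+o(|h|)$. Thus the derivative of $N(\omega_a)$, where it exists, is at most $3cb/2$ in absolute value. Now integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Choose a smooth plurisubharmonic exhaustion $\varphi$ with $\varphi<-1$ on the support of $s$. The set $Y=\{\varphi<0\}$ is relatively compact in $U$. Let $\kappa$ be a smooth convex function with $\kappa=0$ on $(-\infty,0]$ and $\kappa'=1$ on $[1,\infty)$. Then $G=\kappa(-\log(-\varphi))$ is an exhaustion of $Y$ which vanishes near the support of $s$, and $\sQ G\leq\ddbar G$. On $Y$ consider
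$$\omega_a=\omega+\ell^2\,\ddbar G+a\,\ddbar\psi\quad(0\leq a\leq 1),\qquad \omega_*=\ddbar(\psi+\ell^2G).$$
These metrics are complete, since $G$ has bounded gradient for each of them. They are uniformly equivalent and $d\psi$ is bounded, since $Y$ is relatively compact.

We have $\sQ(\psi+\ell^2G)\leq2\ell^2\omega_*$, so \eqref{gromov} gives $N(\omega_*)\leq C\ell$, with $C$ depending only on $n$. As $\omega_*\leq\omega_1\leq2\omega_*$, a bound of the same form holds for $N(\omega_1)$.

Finally $\sQ\psi\leq(\ell^2/a)\,\omega_a$. Hence the primitive $\beta=\frac i2(\bar\partial\psi-\partial\psi)$ of $\ddbar\psi$ satisfies $\|\beta\|_{\infty,\omega_a}\leq\ell/\sqrt a$, which is integrable on $[0,1]$. Proposition \ref{path} bounds $N(\omega_0)$ by a dimensional constant times $\ell$. This proves the theorem, because $\omega_0=\omega$ near the support of $s$.
\end{proof}

\section{Convex functions along conformal martingales}

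From now on $(X,\omega)$ is a connected compact K\"ahler manifold with non-positive sectional curvature, and $X=M/\Gamma$. We fix $o\in M$, put $r=d(o,\cdot)$, and denote by $B_R$ the open ball of radius $R$ about $o$. The inverse of $\exp_x$ is written $\log_x$. We use the following standard facts (\cite{BH}, Chapters II.1 and II.2).
\begin{itemize}
\item The distance is convex on $M\times M$, and $\Hess\frac12d(x,\cdot)^2\geq1$.
\item The maps $\log_x$ and the nearest point projections to closed convex sets are $1$-Lipschitz.
\item The union of all lines parallel to a given geodesic line is closed and convex, and splits isometrically with these lines as the factor $\R$. Any two of them bound a flat totally geodesic strip.
\end{itemize}

Ampleness of $K_X$ enters only through the next lemma. We claim no novelty for it; for the hyperbolicity of these manifolds see \cite{Zh} and the recent preprint \cite{NH}.

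\begin{lemma}\label{discs}
If $K_X$ is ample, then the flat totally geodesic complex discs in $M$ have bounded radius.
\end{lemma}

\begin{proof}
Let $\sR$ be the curvature operator, with the sign for which $k(u,w)=\ip{\sR(u\wedge w)}{u\wedge w}\leq0$. Let $u$ be tangent to such a disc, so that $k(u,Ju)=0$. For any $w$ the bivector $w\wedge Ju-u\wedge Jw$ is anti-invariant under $J$, and so lies in the kernel of $\sR$. Hence
$$0\geq k(u+tw,Ju-tJw)=-2t^2\ip{\sR(u\wedge Ju)}{w\wedge Jw}+t^4k(w,Jw).$$
It follows that $\ip{\sR(u\wedge Ju)}{w\wedge Jw}=k(u,w)+k(u,Jw)$ is non-negative. Thus $k(u,w)=0$ for all $w$, and the Ricci form vanishes on the disc.

By ampleness there are $\varphi\in C^\infty(X)$ and $\delta>0$ with $-\Ric+\ddbar\varphi\geq\delta\omega$. On the disc the Euclidean Laplacian of $\varphi$ is therefore at least $2\delta$. If the disc has radius $R$, the oscillation of $\varphi$ is at least $\delta R^2/2$.
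\end{proof}

\subsection{Conformal martingales}
For a symmetric bilinear form $H$ on $T_xM$ put
$$\lambda(H)=\min_{|v|=1}\tfrac12\big(H(v,v)+H(Jv,Jv)\big),$$
and for a smooth function $F$ put $\lambda F=\lambda(\Hess F)$. We call a continuous process $(Z_t)_{t\geq0}$ in $M$, adapted to a filtration $(\sF_t)$, a \emph{conformal martingale} if
$$F(Z_t)-\int_0^t\lambda F(Z_s)\,ds$$
is a submartingale for every $F\in C_c^\infty(M)$. The model is Brownian motion on a complex curve. This is a normalized version of the notion studied in \cite{Sch}, phrased so that it passes to limits in law.

We realize all processes on Polish path spaces. By testing on a countable family of functions, one sees that the conditional law of $Z_{s+\cdot}$ given $\sF_s$ is almost surely that of a conformal martingale. So test functions may depend on $\sF_s$-measurable data. We write $\E_s$ for the conditional expectation.

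\begin{lemma}\label{mart}
Let $Z$ be a conformal martingale. For $s\geq0$ and $0<h\leq1$ put $W=\log_{Z_s}Z_{s+h}$. The following hold with $C$ depending only on $X$.
\begin{enumerate}
\item $\E_s|W|^4\leq Ch^2$.
\item For a vector $\xi$ and a symmetric form $H$ at $Z_s$,
$$\E_s\left[\ip{\xi}{W}+\tfrac12H(W,W)\right]\geq h\,\lambda(H)-C(|\xi|+|H|)\,h^{3/2}.$$
\item Let $F$ be a Lipschitz function, $k$ a bounded continuous function and $A$ a constant. Suppose that at every $x$ there are $\xi$ and $H$, of norm at most $A$, with $\lambda(H)\geq k(x)$ and
$$F(\exp_xw)\geq F(x)+\ip{\xi}{w}+\tfrac12H(w,w)-A|w|^3\qquad(|w|\leq1).$$
Then $F(Z_t)-F(Z_0)-\int_0^tk(Z_s)\,ds$ is a submartingale. In particular this holds with $k=0$ if $F$ is convex and Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=Z_s$ and $D=d(x,\cdot)$. Since the curvature is bounded, $\Hess D^2\leq C(1+D^2)$ and $\Hess D^4\leq C(D^2+D^4)$. Apply the definition to $-D^2$ and then to $-D^4$, stopping at the exit from large balls. Gronwall's lemma gives (i).

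For (ii), apply the definition to the function $F$ obtained by composing the given polynomial with $\log_x$ and multiplying by a cutoff which equals $1$ on the unit ball about $x$. Its Hessian at $x$ is $H$, so $\lambda F\geq\lambda(H)-C(|\xi|+|H|)D$. The cutoff changes the values by at most $C(|\xi|+|H|)D^3$. Both errors are controlled by (i).

In (iii), the assumed inequality holds for all $w$ after enlarging $A$, since $F$ is Lipschitz. By (i) and (ii),
$$\E_s[F(Z_{s+h})-F(Z_s)]\geq h\,k(Z_s)-O(h^{3/2}).$$
Sum over a partition of a time interval and let its mesh tend to zero.
\end{proof}

\subsection{Null pairs}
Let $\sC$ be the space of convex $1$-Lipschitz functions on $M$ modulo constants. It is compact and metrizable for locally uniform convergence, and $\Gamma$ acts on it. A \emph{null pair} is a random pair $(Z,f)$, consisting of a path $Z$ in $M$ and of $f\in\sC$, which has the following properties for $\sF_t=\sigma(f,Z_s:s\leq t)$.
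\begin{itemize}
\item[(a)] $Z$ is a conformal martingale.
\item[(b)] $f(Z_t)-f(Z_0)$ is a martingale.
\item[(c)] The law of the $\Gamma$-orbit of $(Z_{t+\cdot},f)$ does not depend on $t$.
\end{itemize}
By (b) and (c) there is a number $V=V(Z,f)$, the \emph{variance} of the pair, such that
$$\E\big(f(Z_t)-f(Z_0)\big)^2=Vt .$$

\begin{prop}\label{null}
If $K_X$ is ample, then every null pair has variance zero.
\end{prop}

The proof extracts a flat from a convex function without drift, in the spirit of Adams and Ballmann \cite{AB}. An extremal argument forces this flat to be complex.

\begin{proof}
Translating by an $\sF_0$-measurable element of $\Gamma$, we may always assume that $Z_0$ lies in a fixed compact set. By Lemma \ref{mart}(i), every sequence of null pairs then has a subsequence which converges in law. The limit is a null pair, and the variances converge, by the same moment bound. Suppose that the proposition is false. Then the variance attains a positive maximum. We call the pairs attaining it \emph{maximal}.

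Let $\sC_1\subset\sC$ be the closed set of functions $f$ such that
$$\min\{f(y):d(x,y)\leq R\}=f(x)-R\qquad\text{for all }x\in M,\ R>0.$$

\medskip
\emph{Step 1. If $(Z,f)$ is maximal, then $f\in\sC_1$ almost surely.}
Fix $0<b<1$, and let $S$ be the event that $f+br$ is bounded below. This event is $\sF_0$-measurable, and is invariant under $\Gamma$ and under time shifts. On $S$ define
$$f_b(x)=\inf_y\big(f(y)+b\,d(x,y)\big).$$
This function is finite, convex and $b$-Lipschitz. The difference $f-f_b$ is non-negative and does not depend on the additive normalization of $f$. By (b), Lemma \ref{mart}(iii) and Jensen's inequality, the process
$$\mathbf 1_S\cdot\min\{(f-f_b)(Z_t),\,j\}$$
is a bounded supermartingale for every $j>0$. By (c) its first and second moments are constant. So it is a martingale whose increments have zero variance, and it is constant in $t$. Hence $f_b$ and $f$ have the same increments along $Z$ on $S$.

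Replacing $f$ by $f_b/b$ on $S$ therefore gives a null pair. Its variance exceeds $V(Z,f)$ by
$$(b^{-2}-1)\,\E\big[\mathbf 1_S\,(f(Z_1)-f(Z_0))^2\big],$$
so this expectation is zero. Conditioning on the complement of $S$ now gives a null pair of variance $V(Z,f)/(1-\mathbf P(S))$. Thus $\mathbf P(S)=0$.

If $f\notin\sC_1$, then $f\geq f(x)-bR$ on the sphere of radius $R$ about $x$, for some $x$, $R$ and some rational $b\in(0,1)$. By convexity $f\geq f(x)-b\,d(x,\cdot)$ outside that sphere, and $f+br$ is bounded below. This completes Step 1.

\medskip
For $f\in\sC_1$ the minimum in the definition of $\sC_1$ is attained at a unique point, since the midpoint of two minimizers would violate the Lipschitz bound. So there is a unique unit speed geodesic $\gamma_x:\R\to M$ with
$$\gamma_x(0)=x,\qquad f(\gamma_x(\tau))=f(x)-\tau\quad(\tau\geq0).$$
By uniqueness it depends continuously on $(x,f)$. Put $\pi x=\gamma_x(1)$, so that $\gamma_{\pi x}=\gamma_x(1+\cdot)$.

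\medskip
\emph{Step 2. If $(Z,f)$ is maximal, then so is $(\pi Z,f)$.}
Since $f\circ\pi=f-1$, only (a) needs proof. The point $\pi x$ minimizes $f+\frac12d(x,\cdot)^2$, and the minimum is $f(x)-\frac12$. We perturb this problem. Fix $F\in C_c^\infty(M)$, on which constants may now depend. For small $\delta>0$ put
$$G_\delta(x)=\min_y\Big(f(y)+\delta F(y)+\tfrac12d(x,y)^2\Big).$$
The function being minimized is strongly convex, uniformly in $\delta$. Consequently its minimizer $\pi_\delta x$ is unique, depends on $x$ in a uniformly Lipschitz way, and satisfies $d(\pi_\delta x,\pi x)\leq C\delta$. It follows that $G_\delta$ is Lipschitz and that, uniformly on $M$,
\begin{equation}\label{moreau}
G_\delta=f-\tfrac12+\delta\,F\circ\pi+O(\delta^2).
\end{equation}

Let $x'=\exp_xw$ with $|w|\leq1$. Put $y=\pi_\delta x$, $y'=\pi_\delta x'$ and $w'=\log_yy'$, so that $|w'|\leq C|w|$. Let $T$ be parallel transport along the segment from $x$ to $y$. By the second variation formula and the sign of the curvature, the Hessian of $\frac12d^2$ on $M\times M$ in the direction $(w,w')$ is at least $|w'-Tw|^2$. Taylor's formula, and the minimality of $y$ together with the convexity of $f$, give
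\begin{align*}
\tfrac12d(x',y')^2-\tfrac12d(x,y)^2&\geq-\ip{\log_xy}{w}-\ip{\log_yx}{w'}+\tfrac12|w'-Tw|^2-C|w|^3,\\
F(y')-F(y)&\geq\ip{\nabla F(y)}{w'}+\tfrac12\Hess_yF(w',w')-C|w|^3,\\
f(y')-f(y)&\geq\ip{\log_yx-\delta\nabla F(y)}{w'}.
\end{align*}
Multiply the second inequality by $\delta$, add the three, and complete the square in $w'-Tw$. The result is
$$G_\delta(x')-G_\delta(x)\geq-\ip{\log_xy}{w}+\tfrac\delta2\Hess_yF(Tw,Tw)-C\delta^2|w|^2-C|w|^3 .$$
The metric is K\"ahler, so $T$ commutes with $J$. Since $\lambda F$ is Lipschitz, Lemma \ref{mart}(iii) applies to $G_\delta$ with $k=\delta\,(\lambda F)\circ\pi-C\delta^2$. Subtract the martingale $f(Z_t)-f(Z_0)$, divide by $\delta$ and let $\delta\to0$. By \eqref{moreau}, the process $F(\pi Z_t)-\int_0^t\lambda F(\pi Z_s)\,ds$ is a submartingale.

\medskip
\emph{Step 3. There is a maximal pair for which the lines $\gamma_{Z_t}$ are almost surely all parallel.}
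Start from a maximal pair $(Z',f')$, and let $(Z,f)$ be a subsequential limit of the maximal pairs $(\pi^jZ',f')$, translated as above. For integers $m\geq-j$ the process $\gamma_{\pi^jZ'_t}(m)=\pi^{j+m}Z'_t$ is a conformal martingale. Lemma \ref{mart}(i) therefore gives, in the limit,
$$\E\,d\big(\gamma_{Z_0}(m),\gamma_{Z_t}(m)\big)\leq C(1+t)\qquad\text{for all integers }m.$$
The function $\tau\mapsto d(\gamma_{Z_0}(\tau),\gamma_{Z_t}(\tau))$ is convex. So it is constant, or else it tends to infinity at one end of $\R$. By Fatou's lemma it is almost surely constant. This holds simultaneously for all rational $t$, and then for all $t$ by continuity.

\medskip
\emph{Step 4. The conjugate pair.}
Let $(Z,f)$ be as in Step 3, and let $P$ be the union of the lines parallel to $\gamma_{Z_0}$. For $x\in P$ let $u(x)$ be the unit tangent vector of the oriented line through $x$. The coordinate $b$ on the factor $\R$ of $P$ satisfies
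$$b(y)-b(x)=\ip{u(x)}{\log_xy}.$$
If $x$ and $y$ lie on the path $Z$, then
$$f(x)-f(y)+\tau\leq d(x,\gamma_y(\tau))=\tau+b(y)-b(x)+o(1)\qquad(\tau\to\infty).$$
Exchanging $x$ and $y$, we see that $f+b$ is constant along $Z$.

We claim that there is a function $a$ on $P$ with
\begin{equation}\label{conjugate}
a(y)-a(x)=\ip{Ju(x)}{\log_xy}\qquad(x,y\in P).
\end{equation}
Denote the right-hand side by $\alpha(x,y)$. Translating the segment $[x,y]$ by $\tau$ along the lines sweeps out a flat totally geodesic parallelogram. Since $\omega$ is parallel, its integral over this parallelogram is $\tau\alpha(x,y)$. Now fill a geodesic triangle $xyz$ in $P$ by a geodesic cone, and translate the cone by $\tau$. Stokes' theorem on the resulting Lipschitz prism shows that $\tau(\alpha(x,y)+\alpha(y,z)+\alpha(z,x))$ is, up to sign, the difference of the integrals of $\omega$ over the two ends. These integrals are bounded independently of $\tau$. So the cyclic sum vanishes, which proves the claim.

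By \eqref{conjugate} the function $a$ is $1$-Lipschitz and affine along the geodesics of $P$. It extends to an element of $\sC$ by
$$\tilde a(z)=\inf_{y\in P}\big(a(y)+d(z,y)\big).$$
This element is an equivariant Borel function of $(Z_0,f)$, and by Step 3 it is unchanged if $Z_0$ is replaced by $Z_t$. Hence $(Z,\tilde a)$ satisfies (a) and (c). Lemma \ref{mart}(ii), applied with $\xi=\pm Ju$ and $H=0$ and summed over partitions, gives (b).

The quadratic form $H(w,w)=\ip uw^2-\ip{Ju}w^2$ satisfies $\lambda(H)=\lambda(-H)=0$. Using Lemma \ref{mart}(ii) again, we get
$$\big(V(Z,f)-V(Z,\tilde a)\big)\,h=\E\,H(W,W)=O(h^{3/2}).$$
Thus the two variances agree, and $(Z,\tilde a)$ is maximal.

\medskip
\emph{Step 5. Conclusion.}
By Step 1, $\tilde a\in\sC_1$ almost surely. Fix such an outcome, a point $x\in P$ and $R>0$. There is a point $z$ with $d(x,z)=R$ and $\tilde a(z)=a(x)-R$. Let $y$ be its nearest point in $P$. Then $d(y,y')\leq d(z,y')$ for all $y'\in P$. It follows that $d(x,y)\leq R$ and $a(y)\leq\tilde a(z)=a(x)-R$. By \eqref{conjugate} this forces
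$$\log_xy=-R\,Ju(x).$$
The lines through $x$ and $y$ therefore bound a flat totally geodesic strip of width $R$ whose tangent plane at $x$ is complex. As $J$ is parallel, the strip is a complex curve. Since $R$ is arbitrary, this contradicts Lemma \ref{discs}.
\end{proof}

\section{Estimates on large balls}

We now turn Proposition \ref{null} into a differential inequality by Hahn--Banach duality, as in the work of Sullivan \cite{Su} and Harvey--Lawson \cite{HL}. To pass from measures to processes we use the compact case of the extension of Echeverr\'ia's theorem due to Kurtz and Stockbridge (\cite{KS}, Theorem 2.2).

\begin{theorem}[Kurtz--Stockbridge]\label{KS}
Let $E$ and $U$ be compact metric spaces, and let $\sD\subset C(E)$ be a dense subalgebra containing the constants. Let $\sA:\sD\to C(E\times U)$ be a linear map such that $\sA\Phi(z,u)\leq0$ for all $u$ whenever $\Phi$ attains its maximum at $z$. Let $\mu=\mu_0(dz)\,\eta(z,du)$ be a probability measure on $E\times U$ with $\int\sA\Phi\,d\mu=0$ for all $\Phi\in\sD$. Then there is a stationary process $\zeta$ in $E$, with marginal law $\mu_0$, such that
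\begin{equation}\label{mp}
\Phi(\zeta_t)-\int_0^t\!\!\int_U\sA\Phi(\zeta_s,u)\,\eta(\zeta_s,du)\,ds
\end{equation}
is a martingale for every $\Phi\in\sD$.
\end{theorem}

Put $\rho=\sqrt{1+r^2}$. This function is smooth, convex and $1$-Lipschitz.

\begin{prop}\label{corrector}
Suppose that $K_X$ is ample. For every $\varepsilon>0$ there is a smooth function $\varphi$ on $M$ with bounded gradient such that
$$\sQ\rho\leq\varepsilon\,\omega+\ddbar\varphi .$$
\end{prop}

\begin{proof}
We regard a real $(1,1)$-form as the function $v\mapsto$ (its value on $(v,Jv)$). In this way $\omega$ becomes $|v|^2$, while $\ddbar F$ and $\sQ F$ become
$$\sL F(v)=\tfrac12\big(\Hess F(v,v)+\Hess F(Jv,Jv)\big),\qquad \sQ F(v)=\tfrac12\big(dF(v)^2+dF(Jv)^2\big).$$

Let $\overline M$ be the compactification of $M$ by its sphere at infinity. For $y\in M$ put $\rho_y=\sqrt{1+d(y,\cdot)^2}$. For $y$ at infinity let $\rho_y$ be the Busemann function, defined up to a constant. Each $\rho_y$ lies in $\sC$ and is of class $C^2$, and its gradient and Hessian at $x$ are continuous in $(x,y)\in M\times\overline M$. Indeed, by convexity of the norm of Jacobi fields, the Hessian of the distance to a point at distance $R$ differs by at most $1/R$ from that of the Busemann function in the same direction; see \cite{HI}.

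Let $SM$ be the unit tangent bundle, and consider the compact metrizable spaces
$$E=(M\times\overline M)/\Gamma,\qquad \widehat E=(SM\times\overline M)/\Gamma .$$
Let $\sD$ be the algebra of $\Gamma$-invariant functions $\Phi(x,y)$ which are smooth in $x$, with all $x$-derivatives jointly continuous. It is dense in $C(E)$. Differentiating in $x$ only, we obtain continuous functions $\sL\Phi$, $\sL\rho_y\geq0$ and $\sQ\rho_y$ on $\widehat E$. It is enough to find $A\geq0$ and $\Phi\in\sD$ such that
\begin{equation}\label{HB}
\varepsilon-\sQ\rho_y+A\,\sL\rho_y+\sL\Phi
\end{equation}
is positive on $\widehat E$, for then we can take $\varphi=A\rho+\Phi(\cdot,o)$.

Suppose that there are no such $A$ and $\Phi$. The functions \eqref{HB} form a convex set which misses the open cone of positive functions. So they all have non-positive integral against some probability measure $\mu$ on $\widehat E$. This means that
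\begin{equation}\label{mu}
\int\sL\Phi\,d\mu=0\quad(\Phi\in\sD),\qquad\int\sL\rho_y\,d\mu=0,\qquad\int\sQ\rho_y\,d\mu\geq\varepsilon .
\end{equation}
Embed $TX$ isometrically in a trivial bundle $X\times\R^m$, and let $U$ be the unit sphere of $\R^m$. Then $\widehat E\subset E\times U$. Define $\sA\Phi(z,u)$ by evaluating $\sL\Phi$ on the tangential projection of $u$. Theorem \ref{KS} applies and produces a stationary process $\zeta$.

Using \eqref{mp} for the powers of $\Phi$, one finds $\E(\Phi(\zeta_t)-\Phi(\zeta_s))^4\leq C_\Phi(t-s)^2$. Countably many $\Phi$ separate the points of $E$, so $\zeta$ has a continuous version. Lift it to a path $(Z_t,Y_t)$ in the covering space $M\times\overline M$. A function on this space with the regularity required in $\sD$ agrees locally with an element of $\sD$. By stopping, \eqref{mp} is a local martingale for every such function. If $g\in C(\overline M)$, then $g(Y_t)$ and $g(Y_t)^2$ are thus both martingales. Hence $Y_t=Y$ is constant in time. Functions of $x$ alone show that $Z$ is a conformal martingale.

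Conditionally on $Y$, the local martingale property extends by approximation to $C^2$ functions of $x$. We apply it to $f=\rho_Y$ and to $(f-f(Z_0))^2$; Lemma \ref{mart}(i) supplies the integrability. The drift of $f(Z_t)$ is non-negative and has mean zero by \eqref{mu}, so it vanishes. Therefore $(Z,f)$ is a null pair. Since $\sL(F^2)=2F\sL F+2\sQ F$, its variance is $2\int\sQ\rho_y\,d\mu\geq2\varepsilon$. This contradicts Proposition \ref{null}.
\end{proof}

Let $\mathcal B$ be a direct sum of some of the bundles $\Lambda^{p,q}T^*M$. We say that $\mathcal B$ has \emph{property} (G) if, for every $\varepsilon>0$ and all sufficiently large $R$,
$$\|s\|\leq\varepsilon R\,\sE(s)\qquad\text{for all }s\in C_c^\infty(B_R,\mathcal B).$$
Both $\|s\|^2$ and $\sE(s)^2$ are additive over bidegrees, so this can be checked on each summand.

\begin{cor}\label{balls}
If $K_X$ is ample, then $\Lambda^{p,q}T^*M$ has property {\rm (G)} whenever $p+q\neq n$.
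\end{cor}

\begin{proof}
Take $\varphi$ from Proposition \ref{corrector} and put $\psi=\rho^2+\varphi/\varepsilon$. Since $\ddbar\rho^2\geq2\omega$, we have
$$\ddbar\psi\geq\omega+\varepsilon^{-1}\sQ\rho .$$
As $d\varphi$ is bounded, there is a constant $C_\varepsilon$ with
$$\sQ\psi\leq8\rho^2\,\sQ\rho+C_\varepsilon\,\omega\leq(8\varepsilon\rho^2+C_\varepsilon)\,\ddbar\psi .$$
The ball $B_R$ has the plurisubharmonic exhaustion $-\log(R^2-r^2)$. So for large $R$, Theorem \ref{estimate} applies to it with $\ell=3\sqrt\varepsilon\,R$. Since $\varepsilon$ is arbitrary, the corollary follows.
\end{proof}

\section{Non-vanishing in the middle degree}

We first remove the condition on supports from property (G). Write $\|s\|_{B_R}$ for the $L^2$ norm over $B_R$.

\begin{lemma}\label{local}
Suppose that $\mathcal B$ has property {\rm (G)}. Then for every $\varepsilon>0$ and all sufficiently large $R$, every section $s$ of $\mathcal B$ in the domain of $\sE$ satisfies
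$$\|s\|_{B_R}\leq\varepsilon R\,\sE(s).$$
\end{lemma}

\begin{proof}
We may assume that $s$ is smooth and compactly supported. Let $\varepsilon\leq1/16$, and suppose that the inequality in (G) holds for $R\geq R_0$. Choose a cutoff $0\leq\kappa\leq1$ which equals $1$ on $B_R$, is supported in $B_{2R}$, and has $|d\kappa|\leq2/R$. Then
$$\|s\|_{B_R}\leq2\varepsilon R\,\sE(\kappa s)\leq2\varepsilon R\,\sE(s)+4\varepsilon\|s\|_{B_{2R}} .$$
So the function $m(R)=\|s\|_{B_R}/R$, which is bounded for $R\geq R_0$, satisfies $m(R)\leq2\varepsilon\sE(s)+\frac12m(2R)$. Taking the supremum over $R\geq R_0$ gives $m(R)\leq4\varepsilon\sE(s)$.
\end{proof}

Fix $p$, and let $D=\sqrt2(\bar\partial+\bar\partial^*)$ act on $\Lambda^{p,*}=\bigoplus_q\Lambda^{p,q}T^*M$. This operator is essentially self-adjoint, and $\|Ds\|=\sE(s)$. The next statement is a quantitative form of the index obstruction of Gromov and Lawson \cite{GL} (see also \cite{Lo}). We prove it by a deformation of Witten's type \cite{Wi}. It does not use the ampleness of $K_X$.

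\begin{prop}\label{index}
The bundle $\Lambda^{p,*}$ does not have property {\rm (G)}.
\end{prop}

\begin{proof}
Let $x_1,\ldots,x_{2n}$ be the components of $\log_o$ in an orthonormal basis. Then $|dx_j|\leq1$ and $\sum x_j^2=r^2$. Let $S$ be the graded spinor space of dimension $2^n$, with odd, anticommuting, self-adjoint involutions $e_1,\ldots,e_{2n}$. Let $\epsilon=(-1)^q$ be the grading of $\Lambda^{p,*}$. For $t>0$ consider the odd operator
$$D_t=D\otimes1+t\sum_jx_j\,\epsilon\otimes e_j$$
on $\Lambda^{p,*}\otimes S$. It is essentially self-adjoint because $M$ is complete \cite{Ch}, and
\begin{equation}\label{square}
D_t^2=D^2+t^2r^2+t\sum_j[D,x_j]\,\epsilon\otimes e_j .
\end{equation}
The last sum has norm at most $2n$. Hence the domain of $D_t$ consists of the $s\in L^2$ with $Ds\in L^2$ and $rs\in L^2$. This domain is independent of $t$ and embeds compactly in $L^2$. So $D_t$ has discrete spectrum, and its graded index is independent of $t$.

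We compute the index as $t\to\infty$. In the coordinates $\sqrt t\,x_j$, the coefficients of $t^{-1/2}D_t$ converge on compact sets to those of the operator $D_1$ of flat $\C^n$. By \eqref{square}, unit sections with $\|D_ts\|^2=O(t)$ have, in these coordinates, bounded local Sobolev norms and uniformly small mass outside large compact sets. Rellich's lemma and the min-max principle show that the eigenvalues of $t^{-1}D_t^2$ in each parity converge, with multiplicity, to those of the flat model.

In the flat model $D^2+r^2$ is the harmonic oscillator, with lowest eigenvalue $2n$. The $2n$ summands in the last term of \eqref{square} are commuting involutions. Their joint eigenspaces all have dimension $\binom np$, and their product is the grading up to sign. Thus the kernel of the model has dimension $\binom np$ and lies in a single parity. Non-zero eigenvalues of $D_t^2$ occur equally often in both parities. We conclude that $D_t$ has index $\pm\binom np\neq0$.

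So for every $t>0$ there is a section $s\neq0$ with $D_ts=0$. By \eqref{square},
$$\|Ds\|^2+t^2\|rs\|^2\leq2nt\,\|s\|^2 .$$
Taking $t=4n/R^2$, we obtain $\|s\|^2_{B_R}\geq\frac12\|s\|^2$ and $R^2\|Ds\|^2\leq8n^2\|s\|^2$. If $\Lambda^{p,*}$ had property (G), then Lemma \ref{local}, applied to the components of $s$ with $\varepsilon<1/(4n)$ and $R$ large, would contradict these two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii). By Corollary \ref{balls} and Lemma \ref{local}, $\sH^{p,q}(M)=0$ for $p+q\neq n$. Suppose that also $\sH^{p,n-p}(M)=0$. Then $D$ has zero kernel, so the forms $D\sigma$ with $\sigma\in C_c^\infty(M,\Lambda^{p,*})$ are dense in $L^2$.

Fix $\varepsilon>0$, let $R$ be large, and let $s$ be a smooth $(p,n-p)$-form compactly supported in $B_R$. Given $\sigma$, let $\sigma'$ be obtained from it by deleting the component of degree $n$. The form $Ds$ is supported in $B_R$ and has no component of degree $n$. So Lemma \ref{local}, applied to $\sigma'$, gives
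$$|\ip{s}{D\sigma}|=|\ip{Ds}{\sigma'}|\leq\sE(s)\,\|\sigma'\|_{B_R}\leq\varepsilon R\,\sE(s)\,\sE(\sigma')\leq\varepsilon R\,\sE(s)\,\|D\sigma\| .$$
By density $\|s\|\leq\varepsilon R\,\sE(s)$. Together with Corollary \ref{balls}, this shows that $\Lambda^{p,*}$ has property (G), contrary to Proposition \ref{index}.

The remaining implications are known. The implication (ii)$\Rightarrow$(iii) follows from \eqref{atiyah} and the vanishing theorem of \cite{CX} and \cite{JZ}, which identify the integer $(-1)^{n-p}\chi(\Omega_X^p)$ with $h^{p,n-p}_{(2)}(X)$. The Hirzebruch--Riemann--Roch theorem gives (iii)$\Rightarrow$(iv).

The bundle $\Omega_X^1$ is nef, so its Chern numbers lie between $0$ and $c_1(K_X)^n$ (\cite{DPS}, Corollary 2.6). Thus (iv) implies $\int_X(-\Ric)^n>0$, and (v) follows since $\Ric\leq0$. Finally, (v) makes $K_X$ big by the theorem of Siu and Demailly, and a non-positively curved compact K\"ahler manifold of general type has ample canonical bundle (\cite{Zh}, \S2.4; \cite{Li}, Corollary 2.9).
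\end{proof}

\section{Inequalities for Chern numbers and Hodge numbers}

In this section $X$ has non-positive sectional curvature and $K_X$ is ample. The next corollary is deduced from Theorem \ref{main} exactly as Li \cite{Li} deduces it from Gromov's theorem in the K\"ahler hyperbolic case.

\begin{cor}\label{chern}
Write $\sum_p\chi(\Omega_X^p)\,y^p=\sum_jK_j\,(y+1)^j$. Then
$$(-1)^{n+j}K_j\geq\binom{n+1}{j+1}\qquad(0\leq j\leq n).$$
In particular, with $c_i=c_i(X)$,
$$(-1)^nc_n\geq n+1,\qquad(-1)^n\Big(\frac{n(3n-5)}2\,c_n+c_1c_{n-1}\Big)\geq2(n-1)n(n+1).$$
\end{cor}

\begin{proof}
By Theorem \ref{main},
$$(-1)^{n+j}K_j=\sum_p\binom pj(-1)^{n-p}\chi(\Omega_X^p)\geq\sum_{p=0}^n\binom pj=\binom{n+1}{j+1}.$$
The special cases follow from the formulas $K_0=c_n$ and $12K_2=\frac12n(3n-5)c_n+c_1c_{n-1}$, recalled in \cite{Li}, Section 3.
\end{proof}

All these inequalities, and those of Theorem \ref{main}(iii), are equalities for ball quotients with $\chi(K_X)=1$, by Hirzebruch proportionality. Curves of genus two and fake projective planes are examples.

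We end by writing out Theorem \ref{main}(iii) in terms of the ordinary Hodge numbers, with $q=h^{1,0}$. For threefolds it reads
$$h^{3,0}\geq h^{2,0}-q+2,\qquad h^{2,1}\geq h^{1,1}+h^{2,0}-q+1 .$$
The second inequality is equivalent to $-e(X)\geq2\chi(K_X)+2$. For fourfolds it reads
$$h^{4,0}\geq h^{3,0}-h^{2,0}+q,\qquad h^{2,2}\geq2h^{2,1}-2h^{2,0}+1,$$
$$h^{3,1}\geq h^{3,0}+h^{2,1}-h^{1,1}+q+1 .$$

\end{document}
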